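\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\bS}{\mathbb S}
\newcommand{\ft}{\mathfrak t}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\vt}{\vartheta}
\newcommand{\Kn}{\mathrm{Kn}}

\begin{document}

\title{Implosion for the three-dimensional Navier--Stokes--Fourier system with Chapman--Enskog transport coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a viscous, heat-conducting ideal gas whose viscosity and conductivity are proportional to a power $\theta^\omega$ of the temperature. For a monatomic gas and every rational $\omega>0$, including hard spheres and Maxwell molecules, we construct $C^\infty$ solutions without vacuum whose density becomes infinite in finite time. For Maxwell molecules, the velocity and the temperature can become infinite as well. The initial temperature vanishes at exactly one point. Before the singular time, our solutions are limits of classical solutions with strictly positive temperature.
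\end{abstract}

\section{Introduction}

\subsection{The system}

This paper concerns the Navier--Stokes--Fourier system for the density $\rho$, velocity $u$ and temperature $\theta$ of an ideal gas on $\T^3=(\mathbb R/2\pi\mathbb Z)^3$:
\begin{equation}\tag{NSF}\label{NSF}
\left\{\begin{aligned}
&D_t\rho+\rho\dv u=0,\\
&\rho D_tu+\nabla(\rho\theta)=\dv(\theta^\omega\bS(\nabla u)),\\
&c_v\rho D_t\theta+\rho\theta\dv u=\kappa\dv(\theta^\omega\nabla\theta)+\theta^\omega\bS(\nabla u):\nabla u .
\end{aligned}\right.
\end{equation}
Here $D_t=\partial_t+u\cdot\nabla$, $c_v=1/(\gamma-1)$ with $\gamma>1$, and
\[
\bS(G)=\mu\left(G+G^T-\tfrac23(\operatorname{tr}G)I\right)+\eta(\operatorname{tr}G)I .
\]
The constants $\mu,\kappa>0$ and $\eta\ge0$ are arbitrary.

The Chapman--Enskog expansion of the Boltzmann equation \cite{CC} gives \eqref{NSF} with $\gamma=5/3$ and $\eta=0$. An intermolecular force proportional to $r^{-p}$ leads to $\omega=\frac12+\frac2{p-1}$. In particular, $\omega=\frac12$ for hard spheres and $\omega=1$ for Maxwell molecules. Constant coefficients correspond to $\omega=0$, which lies outside this range.

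\subsection{Main results}

Smooth solutions with positive density and temperature exist for a short time \cite{VH,Ka}; see \cite{DXZ} for power-law coefficients and far-field vacuum. The first breakdown results for viscous gases \cite{Xin,XY} relied on vacuum. Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} constructed \emph{implosions}, in which the density blows up, for barotropic flows with constant viscosity. Their work was extended to $\gamma=7/5$ in \cite{BCG}, to $\gamma=5/3$ in \cite{SWWZ}, and to viscosities given by a small power of the density in \cite{CLZ}. Very recently, Gu and Huang \cite{GH} obtained implosion for the heat-conducting system with constant coefficients and positive temperature.

These constructions perturb self-similar Euler flows, which is possible only if dissipation is of lower order. Suppose that at time $s$ before the collapse the length, density and temperature have sizes $s^\beta$, $s^{-\alpha}$ and $s^{2\beta-2+\lambda}$. Then viscous heating is of lower order when
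\begin{equation}\label{dstar}
\delta_*:=\alpha-1+(\omega-1)(2\beta-2+\lambda)>0 .
\end{equation}
The smooth isentropic monatomic profiles of \cite{SWWZ} have $\lambda=0$, $\alpha=3(1-\beta)$ and $0<1-\beta<\frac14$. Hence $\delta_*=(1-\beta)(5-2\omega)-1$ is negative for \emph{every} $\omega\ge\frac12$. To our knowledge, whether \eqref{NSF} admits a smooth implosion for any of the kinetic exponents has remained open.

The work closest to ours is that of Chen, Shkoller and Vicol \cite{CSV}. They found smooth non-isentropic Euler implosions whose pressure vanishes at the center, and studied their stability within the Euler equations. They also observed that the exponents of these profiles satisfy the formal scaling condition for a hydrodynamic limit. The remaining difficulty is that dissipation need not be a perturbation near a zero of $\theta$. Heat conduction and viscous heating both tend to remove the zero, and for $\omega<1$ the heating term is not Lipschitz in $\theta$.

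We overcome this using two ideas that Jeong and Kang \cite{JK} developed for the inviscid Keller--Segel system of consumption type. The first is that an energy with weights depending on the solution can retain its top-order cancellation where the solution vanishes. The second is that the Taylor coefficients at such a zero obey closed ordinary differential equations, which may blow up. We use the second idea to all orders, and the first to control everything that the Taylor series does not see.

Throughout, the initial time is $-T<0$ and the singular time is $0$.

\subsubsection{Monatomic gases}

\begin{mainthm}[Implosion for all rational exponents]\label{A}
Let $\gamma=5/3$, $\eta=0$, and let $\omega>0$ be rational. There are $T>0$, $\beta>1$ and a solution of \eqref{NSF} with $\rho,u,\theta,\theta^\omega\in C^\infty([-T,0)\times\T^3)$, such that $\theta>0$ for $x\neq0$ and
\[
\rho(t,x)\approx(|t|+|x|^{1/\beta})^{-3}.
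\]
The solution extends smoothly to $t=0$ away from $x=0$. For hard spheres one can take $\beta=\frac32$ and $\theta\approx|x|^8(|t|+|x|^{2/3})^{-10}$, so that the pressure also blows up: $\|\rho\theta(t)\|_{L^\infty}\approx|t|^{-1}$.
\end{mainthm}

\subsubsection{Maxwell molecules}

The collapse in Theorem \ref{A} is driven by inertia, and $u$ and $\theta$ remain bounded. For $\omega=1$ we obtain a stronger singularity, in which the pressure acts at leading order.

\begin{mainthm}[Blow-up of density, velocity and temperature]\label{B}
Let $\omega=1$, $1<\gamma<7/3$, $\eta\geq0$ and $\alpha=6/(3\gamma-1)$. For each even $n\ge2$ there are an explicit $\beta=\beta_n$, a time $T>0$ and a $C^\infty$ solution of \eqref{NSF} on $[-T,0)\times\T^3$ with
\[
\rho\approx(|t|+|x|^{1/\beta})^{-\alpha},\qquad\theta\approx|x|^2(|t|+|x|^{1/\beta})^{-2}.
\]
It extends smoothly to $t=0$ away from $x=0$. For $\gamma=5/3$ we have $\beta_n=\frac12+(\frac5{24}+\frac{25}{24n}+\frac1{n^2})^{1/2}$. If moreover $n\ge26$, then $\beta<1$ and all three unknowns blow up:
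\[
\|\rho(t)\|_{L^\infty}\approx|t|^{-3/2},\qquad\|u(t)\|_{L^\infty}\approx|t|^{\beta-1},\qquad\|\theta(t)\|_{L^\infty}\approx|t|^{2\beta-2}.
\]
\end{mainthm}

Theorem \ref{precise} below is a more precise version of both results.

\subsubsection{Uniqueness and strictly positive temperature}

Since the system degenerates at $x=0$, one should check that these solutions are the ones selected by their data $(\rho_0,u_0,\theta_0)$.

\begin{mainthm}[Uniqueness and approximation]\label{C}
Let $(\rho,u,\theta)$ be the solution constructed in Theorem \ref{A} or \ref{B}, and let $-T<T'<0$.
\begin{enumerate}
\item Let $(\rho',u',\theta')$ be a smooth solution on $[-T,T']$ with the same data, $\rho'>0$ and $\theta'\ge0$. If $\omega<1$, assume also that $\theta'\approx\theta$. Then the two solutions coincide.
\item Put $b=1-\omega$ if $\omega<1$, and $b=1$ otherwise. For small $\sigma>0$, the classical solution with data $(\rho_0,u_0,(\theta_0^b+\sigma)^{1/b})$ exists on $[-T,T']$. It converges uniformly to $(\rho,u,\theta)$ as $\sigma\to0$.
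\end{enumerate}
\end{mainthm}

For hard spheres and Maxwell molecules, the data in the second statement converge in $C^\infty$. Thus, even for strictly positive temperature, the density admits no bound in terms of time, $\inf\rho_0$ and a $C^m$ norm of the data. We do not prove that a single solution with $\inf\theta_0>0$ blows up; that question remains open.

Our main tool is the weighted energy inequality of Lemma \ref{key}. We also borrow the following ideas. The profiles in Theorem \ref{B} are those of \cite{CSV}; we include a short proof of the properties we need. Obtaining damping from a singular weight and an outgoing flow is familiar from \cite{CH,CSV}. The velocity profiles in Theorem \ref{A} are the smooth self-similar solutions of Burgers' equation (see \cite{CGM}), and pressure was treated as a perturbation of a dust collapse in \cite{GHJ}. Gradient blow-up at a zero of a degenerate viscosity was proved for a one-dimensional turbulence model in \cite{FG}.

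\subsubsection*{Notation and conventions}

We identify $\T^3$ with $[-\pi,\pi)^3$. Fix a function $\ell_0$, smooth away from $0$, that equals $|x|$ for $|x|\le2$ and is at least $2$ elsewhere. Given $\beta>0$ and $\eps\in[0,1]$, set
\[
s=-t,\qquad\ell=(\eps^2+\ell_0^2)^{1/2},\qquad\ft=s+\ell^{1/\beta},\qquad q=\ell/\ft^{\beta}\in[0,1].
\]
Here $\ell$ and $\ft$ are the local length and time scales. We always have $s\le1$, so $\ft\lesssim1$. Let $X_i=\ell\partial_i$, let $X^I$ denote a product of $|I|$ of these fields, and put $|f|_m=\sum_{|I|\le m}|X^If|$. This is comparable to $\sum_{j\le m}\ell^j|\nabla^jf|$. We write $f\in S(g)$ if $|f|_m\le C_mg$ for all $m$. Constants never depend on $\eps$. For instance $\nabla\ell\in S(1)$, $\ft\in S(\ft)$ and $q\in S(q)$. Finally, $Lu=\dv\bS(\nabla u)=\mu\Delta u+(\frac\mu3+\eta)\nabla\dv u$.

\section{Weighted energy estimates near a zero of the temperature}

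In this section we compare a solution with a reference flow, uniformly as the minimum temperature tends to zero. Where $\rho,\theta>0$, the system \eqref{NSF} reads $\cN[\rho,u,\theta]=0$, with
\begin{align*}
\cN_1&=D_t\log\rho+\dv u,\\
\cN_2&=D_tu+\theta\nabla\log(\rho\theta)-\rho^{-1}\theta^\omega\left(Lu+\omega\bS(\nabla u)\nabla\log\theta\right),\\
\cN_3&=c_vD_t\log\theta+\dv u-\kappa\rho^{-1}\theta^\omega\left(\Delta\log\theta+(1+\omega)|\nabla\log\theta|^2\right)-\rho^{-1}\theta^{\omega-1}\bS(\nabla u):\nabla u .
\end{align*}
We use the classical local theory for symmetric hyperbolic--parabolic systems \cite{VH,Ka} in the following form. Given a smooth force and smooth data with $\rho,\theta>0$, the system ``$\cN=$ force'' has a unique local smooth solution. It continues as long as $(\log\rho,u,\log\theta)$ stays bounded in every $C^m(\T^3)$.

Let $\eps>0$ and $\delta\in(0,1)$. Consider two smooth triples $(\bar\rho,\bar u,\bar\theta)$ and $(\rho,u,\theta)$ with positive densities and temperatures, on a time interval contained in $[-1,0)$. Put $\bar c=\bar\theta^{1/2}$, and define $U=(\vr,w,\vt)$ and $\cR$ by
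\begin{equation}\label{defU}
\rho=\bar\rho e^{\vr},\quad u=\bar u+\bar cw,\quad\theta=\bar\theta e^{\vt},\qquad
\cN[\bar\rho,\bar u,\bar\theta]-\cN[\rho,u,\theta]=(\cR_1,\bar c\,\cR_2,\cR_3).
\end{equation}
Set $\nu=\bar\theta^\omega/(\bar\rho\ell^2)$ and $M=(\ft^{\delta-1}/\nu)^{1/2}$. Our hypotheses are
\begin{gather}
\ell\nabla\log\bar\rho,\ \ell\nabla\log\bar\theta\in S(1),\qquad\bar u,\bar c\in S(\ell/\ft),\qquad\partial_t\log\bar\theta,\ \cR\in S(1/\ft),\tag{H1}\label{H1}\\
M\gtrsim1,\qquad\bS(\nabla\bar u)\in S(M\bar c/\ell),\tag{H2}\label{H2}\\
\beta+\frac s\ell\left(\bar u\cdot\nabla\ell-(\gamma\bar\theta)^{1/2}|\nabla\ell|\right)\ge2c_0>0.\tag{H3}\label{H3}
\end{gather}
Condition \eqref{H2} makes both diffusion and viscous heating subcritical. Condition \eqref{H3} says that sound waves cannot move inward as fast as the scale $s^\beta$ shrinks. With $U_I=X^IU$, define
\[
e_m=\sum_{|I|\le m}\left(\vr_I^2+e^{-\vt}|w_I|^2+c_v\vt_I^2\right),\qquad W=q^{-2K}\ft^{-\delta}\ell^{-3},\qquad E_{m,K}=\int e_mW\,dx .
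\]
Note that $e^{-\vt}|w|^2=|u-\bar u|^2/\theta$. As in \cite{JK}, the weight is the unknown itself.

\begin{lemma}[Key Lemma]\label{key}
Assume \eqref{H1} and \eqref{H2}. There is $\eps_*\in(0,1)$ such that the following holds whenever $m\ge8$, $|U|\le\eps_*$ and $|U|_{\lfloor m/2\rfloor+2}\le A$, with constants depending on $m$, $A$ and the hypotheses.
\begin{enumerate}
\item For $K=0$, we have $\frac d{dt}E_{m,0}\le Cs^{-1}E_{m,0}+C\int\ft|\cR|_m^2W\,dx$.
\item If \eqref{H3} holds and $K\ge K_0(m,A)$, then $\frac d{dt}E_{m,K}\le C_KE_{m,K}+C\int\ft|\cR|_m^2W\,dx$.
\end{enumerate}
\end{lemma}

\begin{remark}
The functions $\ell,\ft,q$ vary by bounded factors on a ball $B(x,c\ell(x))$. The rescaled embedding $H^2\subset L^\infty$ on this ball gives, when $|U|\le1$,
\begin{equation}\label{sob}
|U|_{m-2}\le C_{m,K}\,q^K\ft^{\delta/2}E_{m,K}^{1/2}.
\end{equation}
Since $m-3\ge\lfloor m/2\rfloor+2$ for $m\ge9$, a bound on $E_{m-1,K}$ supplies the constant $A$ at level $m$. Smallness is therefore needed only for $m=8$.
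\end{remark}

\begin{proof}[Proof of Lemma \ref{key}]
We write $U'=(w,\vt)$. In this proof, $C$ is independent of $K$.

\medskip\noindent\textit{(i) The equation for $U$}: Subtraction gives
\begin{equation}\label{Ueq}
\left\{\begin{aligned}
D_t\vr+\bar c\dv w&=-w\cdot(\nabla\bar c+\bar c\nabla\log\bar\rho)-\cR_1,\\
D_tw+\bar ce^\vt\nabla(\vr+\vt)&=-wD_t\log\bar c-w\cdot\nabla\bar u-\bar c(e^\vt-1)\nabla\log(\bar\rho\bar\theta)+J_2-\cR_2,\\
c_vD_t\vt+\bar c\dv w&=-w\cdot(\nabla\bar c+c_v\bar c\nabla\log\bar\theta)+J_3-\cR_3 .
\end{aligned}\right.
\end{equation}
To write the dissipative terms, put
\[
\tilde\nu=\nu e^{\omega\vt-\vr},\qquad G=\frac\ell{\bar c}\nabla(\bar cw),\qquad\Sigma=\frac\ell{\bar c}\bS(\nabla\bar u),\qquad\Sigma_2=\frac{\ell^2}{\bar\theta}\bS(\nabla\bar u):\nabla\bar u .
\]
Then
\begin{align*}
J_2={}&\tilde\nu\ell^2\bar c^{-1}L(\bar cw)+\omega\tilde\nu\left(\bS(G)\ell\nabla\log\theta+\Sigma X\vt\right)+(\tilde\nu-\nu)\left(\ell^2\bar c^{-1}L\bar u+\omega\Sigma\,\ell\nabla\log\bar\theta\right),\\
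J_3={}&\kappa\tilde\nu\left(\ell^2\Delta\vt+(1+\omega)X\vt\cdot\ell\nabla\log(\theta\bar\theta)\right)+\kappa(\tilde\nu-\nu)\ell^2\left(\Delta\log\bar\theta+(1+\omega)|\nabla\log\bar\theta|^2\right)\\
&+\tilde\nu e^{-\vt}(2\Sigma+\bS(G)):G+(\tilde\nu e^{-\vt}-\nu)\Sigma_2 .
\end{align*}
By \eqref{H2}, both $\Sigma$ and $\ell^2\bar c^{-1}L\bar u$ lie in $S(M)$. Also $\Sigma_2\in S(M^2)$, since it is a fixed quadratic form in $\Sigma$. Moreover $\nu\lesssim\nu M\lesssim\nu M^2=\ft^{\delta-1}\lesssim\ft^{-1}$.

Apart from $\cR$, $\tilde\nu\ell^2Lw$ and $\kappa\tilde\nu\ell^2\Delta\vt$, the right-hand side of \eqref{Ueq} therefore has the form
\[
\ft^{-1}F(t,x,U)+\nu MF'(t,x,U,XU'),
\]
with no $F'$ in the first line. The functions $F,F'$ vanish when $(U,XU')=0$. All their derivatives with respect to $X$ and to these arguments are bounded when the arguments are bounded. In particular, $|D_t\vt|\le C/\ft$.

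\medskip\noindent\textit{(ii) Commutators}: The fields $X_i$ commute with $\partial_t$, and $[X_i,X_j]=(\partial_i\ell)X_j-(\partial_j\ell)X_i$. We have $u\cdot\nabla=(\bar u/\ell+\bar cw/\ell)\cdot X$ and $\bar c\nabla=(\bar c/\ell)X$, where $\bar u/\ell,\bar c/\ell\in S(1/\ft)$.

Apply $X^I$ with $|I|\le m$. In each product given by the Leibniz and chain rules, at most one factor carries more than $\lfloor m/2\rfloor+2$ derivatives of $U$. The other factors are bounded by $A$. Hence, pointwise,
\begin{align*}
D_t\vr_I+\bar c\dv w_I&=O(\ft^{-1}|U|_m+|\cR|_m),\\
D_tw_I+\bar ce^\vt\nabla(\vr_I+\vt_I)-\tilde\nu\ell^2Lw_I&=O(\ft^{-1}|U|_m+\nu M|U'|_{m+1}+|\cR|_m),\\
c_vD_t\vt_I+\bar c\dv w_I-\kappa\tilde\nu\ell^2\Delta\vt_I&=O(\ft^{-1}|U|_m+\nu M|U'|_{m+1}+|\cR|_m).
\end{align*}

\medskip\noindent\textit{(iii) Cancellation}: Multiply these equations by $2\vr_I$, $2e^{-\vt}w_I$ and $2\vt_I$, and sum. The acoustic terms combine into $2\bar c\dv\Phi$, where $\Phi=\sum_I(\vr_I+\vt_I)w_I$. We obtain
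\begin{equation}\label{local}
D_te_m+2\bar c\dv\Phi\le2\tilde\nu\ell^2\sum_I\left(e^{-\vt}w_I\cdot Lw_I+\kappa\vt_I\Delta\vt_I\right)+\frac C\ft e_m+C\nu Me_m^{1/2}|U'|_{m+1}+C\ft|\cR|_m^2 .
\end{equation}
Since $(\vr_I+\vt_I)^2\le\gamma(\vr_I^2+c_v\vt_I^2)$, we also have $2\bar c|\Phi|\le(\gamma\theta)^{1/2}e_m$.

\medskip\noindent\textit{(iv) Integration}: Multiply \eqref{local} by $W$ and integrate. We have $\ell|\nabla\log W|\le C(1+K)$. Integrating by parts, we bound the first and third terms on the right by
\[
-c\int\nu\sum_I|XU'_I|^2W+C(1+K)\int\nu Me_m^{1/2}|U'|_{m+1}W\le C(1+K)^2\int\ft^{\delta-1}e_mW .
\]
Here we used $|U'|_{m+1}^2\lesssim\sum_I|XU_I'|^2+e_m$ and Young's inequality.

On the left, the derivatives falling on $u$, $\bar c$ and $\ft^{-\delta}\ell^{-3}$ cost $C/\ft$. For the factor $q^{-2K}$, the identities $\partial_t\log q=\beta/\ft$ and $\nabla\log q=s\nabla\ell/(\ft\ell)$ give
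\[
D_t\log q-(\gamma\theta)^{1/2}|\nabla\log q|=\frac{\Gamma}{\ft},\qquad\Gamma:=\beta+\frac s\ell\left(u\cdot\nabla\ell-(\gamma\theta)^{1/2}|\nabla\ell|\right).
\]
Consequently
\[
\frac d{dt}E_{m,K}\le\int\left(\frac{C-2K\Gamma}{\ft}+C(1+K)^2\ft^{\delta-1}\right)e_mW+C\int\ft|\cR|_m^2W .
\]
Taking $K=0$ proves the first statement. Under \eqref{H3} we have $\Gamma\ge c_0$ for small $\eps_*$, because $s\bar c/\ell\lesssim1$. Since $C(1+K)^2\ft^{\delta-1}\le\ft^{-1}+C_K$, the second statement holds as soon as $2Kc_0\ge C+1$.
\end{proof}

\section{Singularity formation}

We prove Theorems \ref{A} and \ref{B} together. After stating the precise result, we construct the profiles in Subsection \ref{s:prof} and correct their Taylor series in Subsection \ref{s:jet}. Subsection \ref{s:proof} passes to an exact solution. The parameters are chosen as follows.

\medskip\noindent\textit{Case (A).} Under the assumptions of Theorem \ref{A}, take $k\ge4$ such that $k$ and $k\omega$ are even integers. Set
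\[
n=n_0=\max\{2,k-k\omega\},\qquad a=1,\qquad z=1/n,\qquad\lambda=(2k-2)/n-2 .
\]
Then $n$ is even and $n<k-1$, so $\lambda>0$.

\medskip\noindent\textit{Case (B).} Under the assumptions of Theorem \ref{B}, set $k=1$, $\lambda=n_0=0$, $a=2/(3\gamma-1)\in(\frac13,1)$ and $\Theta_0=a(1-a)/2$. Let $z$ be the positive root of
\begin{equation}\label{z}
(z^2-\gamma\Theta_0)n^2-\left((2a-1)z+5\gamma\Theta_0\right)n-2(1-a)=0 .
\end{equation}
The left side is negative at $z_1=(\gamma\Theta_0)^{1/2}$, because $2a-1+5z_1>0$. Indeed, this is clear for $a\geq\frac12$, and $z_1>\frac13$ for $a<\frac12$. Hence $z^2>\gamma\Theta_0$.

\medskip
In both cases we put $\alpha=3a$ and $\beta=a+z$. Condition \eqref{dstar} holds: in Case (A), $\delta_*=2-2\omega$ if $\omega<1$ and $\delta_*\ge2$ otherwise, while in Case (B), $\delta_*=\alpha-1$. Note also that $k\omega\ge1$ and $n_0\ge k-k\omega$.

\begin{theorem}\label{precise}
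In both cases, for small $T>0$, there is a smooth solution of \eqref{NSF} on $[-T,0)\times\T^3$ such that, with $\eps=0$ in the definitions of $\ell,\ft,q$,
\[
\rho\approx\ft^{-\alpha},\qquad|u|\lesssim\ell_0/\ft,\qquad\theta\approx\ft^{2\beta-2+\lambda}q^{2k}.
\]
The function $\theta/\ell_0^{2k}$ is smooth and positive, and $\bS(\nabla u)=O(|x|^{n_0})$ locally uniformly in $t<0$. The solution extends smoothly to $t=0$ for $x\ne0$. Locally uniformly in $y$, as $s\to0$,
\[
\left(s^\alpha\rho,\ s^{1-\beta}u,\ s^{2-2\beta-\lambda}\theta\right)(-s,s^\beta y)\longrightarrow\left(R_*,\ yV_*,\ |y|^2\Theta_*\right)(y),
\]
where $R_*,V_*,\Theta_*$ are given by Lemma \ref{profile}.
\end{theorem}

\begin{remark}
Theorems \ref{A} and \ref{B} follow at once. For hard spheres take $k=4$, which gives $n=2$ and $\lambda=1$. In Case (B) with $\gamma=5/3$ we have $a=\frac12$ and $\Theta_0=\frac18$, and $\beta<1$ is equivalent to $n^2-25n-24>0$. The lower bound on $\|u\|_{L^\infty}$ follows from the convergence and $V_*(0)\neq0$.
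\end{remark}

\subsection{Discussion}

Let $\omega=1$, and insert $\rho=\rho_c(t)$, $u=A(t)x$, $\theta=B(t)|x|^2$ into \eqref{NSF}. As in \cite{JK}, the equations close:
\[
\dot\rho_c=-3A\rho_c,\qquad\dot A+A^2+2B=\frac{6\eta AB}{\rho_c},\qquad c_v(\dot B+2AB)+3AB=\frac{10\kappa B^2+9\eta A^2B}{\rho_c}.
\]
Without dissipation, there is a solution $(\rho_c,A,B)=(s^{-\alpha},-a/s,\Theta_0/s^2)$. Along it, the dissipative terms have relative size $s^{\alpha-1}$. This does not yet prove implosion, since the flow could lose regularity elsewhere before $t=0$. We therefore need a global profile.

Set $\tau=-\log s$, $y=x/s^\beta$ and $D=y\cdot\nabla_y$. For functions $R,V,\Theta$ of $(\tau,|y|)$, write
\begin{equation}\label{ansatz}
\rho=s^{-\alpha}R,\qquad u=s^{-1}xV,\qquad\theta=s^{\lambda-2}|x|^2\Theta .
\end{equation}
We abbreviate
\[
Z=\beta+V,\qquad H=3V+DV,\qquad\Lambda=2+D\log\Theta,\qquad\Kn=s^{\delta_*+\lambda}|y|^{2\omega-2}\Theta^\omega/R .
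\]
Then \eqref{NSF} becomes
\begin{equation}\label{ss}
\left\{\begin{aligned}
&(\partial_\tau+ZD)\log R+\alpha+H=0,\\
&(\partial_\tau+ZD)V+V+V^2+s^\lambda\Theta(\Lambda+D\log R)=\Kn\left[(\tfrac43\mu+\eta)DH+\omega\Lambda(\tfrac43\mu DV+\eta H)\right],\\
&c_v\left[(\partial_\tau+ZD)\log\Theta+2-\lambda+2V\right]+H\\
&\qquad=\kappa\Kn\left[D\Lambda+\Lambda+(1+\omega)\Lambda^2\right]+\frac{\Kn}{s^\lambda\Theta}\left[\tfrac43\mu(DV)^2+\eta H^2\right].
\end{aligned}\right.
\end{equation}
The limiting system as $s\to0$ is obtained by deleting the right-hand sides and, in Case (A), the pressure term $s^\lambda\Theta(\Lambda+D\log R)$.

\subsection{The profiles}\label{s:prof}

\begin{lemma}\label{profile}
The limiting system has a stationary solution $(R_*,V_*,\Theta_*)$, with $\Theta_*=|y|^{2k-2}\tilde\Theta_*$, having the following properties.
\begin{enumerate}
\item $R_*>0$, $V_*$ and $\tilde\Theta_*>0$ are smooth functions of $|y|^n\in[0,\infty)$.
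\item $V_*\ge V_*(0)=-a$, and in Case (B), $\Theta_*\le\Theta_0$.
\item For $|y|\ge1$, the functions $V_*$, $D\log R_*+\alpha/\beta$ and $D\log\Theta_*+(2-\lambda)/\beta$ are $O(|y|^{-1/\beta})$, as are all their $D$-derivatives.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $v=V+a$, so that $Z=z+v$, and regard $D$ as differentiation in $\xi=\log|y|$. The first equation is
\begin{equation}\label{Req}
ZD\log R=-3v-Dv .
\end{equation}
Recall that a one-dimensional unstable manifold of an analytic vector field, with eigenvalue $n$, has an analytic parametrization by $e^{n\xi}=|y|^n$.

\medskip\noindent\textit{Case (A).} The other two equations are
\[
ZDv=v(1-v),\qquad ZD\log\tilde\Theta=-(2k+2)v-\tfrac23Dv .
\]
Take an orbit from $v=0$ to $v=1$. The eigenvalues at these points are $n$ and $-1/\beta$. Integrating the equations for $R$ and $\tilde\Theta$ gives all the assertions.

\medskip\noindent\textit{Case (B).} With $Q=\Theta Z^{\gamma-1}$, eliminating $R$ gives
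\begin{equation}\label{plane}
(Z^2-\gamma\Theta)Dv=Z(a-v)(1-a+v)-\Theta(2z-3\gamma v),\qquad ZD\log Q=-2v/a .
\end{equation}
The point $(v,\Theta)=(0,\Theta_0)$ is an equilibrium. If $g$ denotes the variation of $\log Q$, the linearization is
\[
(z^2-\gamma\Theta_0)Dv=\left((2a-1)z+5\gamma\Theta_0\right)v-2z\Theta_0g,\qquad Dg=-\frac{2v}{az}.
\]
By \eqref{z}, one eigenvalue is $n$ and the other is negative. We follow the branch of the unstable manifold on which $v>0$.

While $v>0$, the function $Q$ decreases strictly and $Z>z$. Hence $\Theta<\Theta_0$ and $Z^2-\gamma\Theta>z^2-\gamma\Theta_0>0$. At a first zero of $v$, the right side of the first equation in \eqref{plane} would be $2z(\Theta_0-\Theta)>0$, which is impossible. The same right side is negative for large $v$. Thus the orbit is global and $v$ is positive and bounded.

For $\xi\ge0$ we have $\Theta\le z^{1-\gamma}Q|_{\xi=0}<\Theta_0$. So $Dv>0$ whenever $v$ is small, and $\liminf_{\xi\to\infty}v>0$. It follows that $Q$ and $\Theta$ tend to zero. Then $ZDv=(a-v)(1-a+v)+o(1)$, which forces $v\to a$. Near the limit point,
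\[
DV=-V/\beta+O(V^2+\Theta),\qquad D\log\Theta=-2/\beta+O(|V|+\Theta).
\]
The convergence is therefore exponential, and these equations give $\Theta\approx e^{-2\xi/\beta}$ and $V=O(e^{-\xi/\beta})$. Integrating \eqref{Req} and differentiating \eqref{plane} yields the remaining assertions.
\end{proof}

\subsection{The Taylor coefficients at the center}\label{s:jet}

Lemma \ref{key} requires an error that vanishes to high order at $x=0$. We achieve this with a correction $Y=(Y_1,Y_2,Y_3)$, setting
\begin{equation}\label{Y}
R=R_*e^{Y_1},\qquad V=V_*+s^{\lambda/2}|y|^{n_0}Y_2,\qquad\Theta=\Theta_*e^{Y_3}.
\end{equation}
Insert this into \eqref{ss}, and divide the second equation by $s^{\lambda/2}|y|^{n_0}$ and the third by $c_v$. The result has the form
\begin{equation}\label{Yeq}
\partial_\tau Y=F(\tau,|y|^2,Y,DY,D^2Y),\qquad F=F_0+\sum_{i=1}^Ne^{-\delta_i\tau}F_i,\qquad\delta_i>0 .
\end{equation}
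Here $F_0,\dots,F_N$ are smooth and independent of $\tau$, and $F_0(\cdot,0,0,0)=0$.

In Case (B) this is immediate, with the single exponent $\delta_*$. In Case (A) we have $\eta=0$, and $V+1$ is divisible by $|y|^n$. Up to smooth factors, the terms that were deleted in the limiting system become:
\begin{itemize}
\item pressure: $s^{\lambda/2}|y|^{2k-2-n}$;
\item viscous force: $s^{\delta_*+\lambda/2}|y|^{2k\omega-2}$;
\item heat conduction: $s^{\delta_*+\lambda}|y|^{2k\omega-2}$;
\item viscous heating: $s^{\delta_*}|y|^{2(n-k+k\omega)}$.
\end{itemize}
Every power of $s$ is positive, and every power of $|y|$ is even and nonnegative. This is the reason for our choice of $k$ and $n$.

\begin{lemma}\label{jet}
There are $\delta\in(0,1)$ with $\delta<\min_i\delta_i$, a number $\tau_0$, and a smooth radial function $Y(\tau,y)$ for $\tau\ge\tau_0$, supported in $|y|<1$, with the following properties. All derivatives of $Y$, including order zero, are $O(e^{-\delta\tau})$. The error $r=\partial_\tau Y-F$ satisfies
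\[
|\nabla_y^jr|\le C_{j,K}e^{-\delta\tau}|y|^K\qquad\text{for }|y|\le1\text{ and all }j,K .
\]
\end{lemma}

\begin{proof}
We first find a formal solution $\sum_jy_j(\tau)|y|^{2j}$. Since $D|y|^{2j}=2j|y|^{2j}$, the equations for the coefficients are closed:
\[
y_0'=F(\tau,0,y_0,0,0),\qquad y_j'=A_j(\tau)y_j+f_j(\tau,y_0,\dots,y_{j-1})\quad(j\ge1).
\]
For $j\geq0$, the matrix $A_j(\tau)$ is $(\partial_Y+2j\partial_{DY}+4j^2\partial_{D^2Y})F$ evaluated at $(\tau,0,y_0,0,0)$. Let $A_j^\infty$ be the same expression for $F_0$ at the origin. Choose $0<\delta<\min\{1,\delta_1,\dots,\delta_N\}$ so that no $A_j^\infty$ has an eigenvalue with real part $-\delta$. This excludes countably many values.

Consider the norm $\sup_{\tau\ge\tau_j}e^{\delta\tau}|\cdot|$. In this norm, $\frac d{d\tau}-A_j^\infty$ has a right inverse bounded independently of $\tau_j$. To construct it, integrate from $\tau_j$ on the spectral subspace with real parts below $-\delta$, and from $+\infty$ on the complementary one.

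The function $F(\tau,0,y_0,0,0)-A_0^\infty y_0$ is $O(e^{-\delta\tau})$ at $y_0=0$. Its Lipschitz constant tends to zero as $\tau\to\infty$ and $y_0\to0$. For large $\tau_0$, the contraction principle thus gives a solution $y_0=O(e^{-\delta\tau})$. Inductively, $f_j=O(e^{-\delta\tau})$ and $A_j(\tau)\to A_j^\infty$. The same argument gives $y_j=O(e^{-\delta\tau})$ on some $[\tau_j,\infty)$, and this extends to $[\tau_0,\infty)$ because the equation is linear. By the equations, all $\tau$-derivatives of each $y_j$ are $O(e^{-\delta\tau})$.

Take a radial cutoff $\psi$, supported in $|y|<1$ and equal to $1$ near $0$. Set
\[
Y=\sum_j\psi(L_jy)\,y_j(\tau)|y|^{2j}.
\]
We choose $L_j\ge1$ so large that the derivatives of order less than $j$ of the $j$-th term are at most $2^{-j}e^{-\delta\tau}$. Then all derivatives of $Y$ and $r$ are $O(e^{-\delta\tau})$ on $|y|\le1$. The Taylor series of $r$ at $y=0$ vanishes, so Taylor's theorem concludes the proof.
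\end{proof}

Decreasing $\delta$ if necessary, we assume $\delta\le\delta_*$, and also $\delta\le\lambda/2$ in Case (A).

\subsection{Proof of Theorem \ref{precise}}\label{s:proof}

\noindent\textit{(i) The reference flow}: Let $(\rho^a,u^a,\theta^a)$ be given by \eqref{ansatz}, \eqref{Y} and Lemma \ref{jet}. Take a smooth $0\le\chi\le1$, supported in $|x|<2$ and equal to $1$ for $|x|\le1$. For small $s$, and $0\le\eps\le s^\beta$, define
\[
\bar\rho=(\rho^a)^\chi,\qquad\bar u=\chi u^a,\qquad\bar\theta_0=(\theta^a)^\chi,\qquad\bar\theta=\bar\theta_0\,(\ell/\ell_0)^{2k}.
\]
For $\eps>0$, the temperature $\bar\theta$ is smooth and positive. We distinguish three regions.

If $|y|\le1$, then $\ft\approx s$ and $\ell\lesssim s^\beta$. Here $\bar\theta=s^{2\beta-2+\lambda}(\ell/s^\beta)^{2k}\tilde\Theta_*e^{Y_3}$, and smooth functions of $y$ belong to $S(1)$. If $s^\beta\le|x|\le1$, then $Y=0$, $\ell\approx|x|$, $q\approx1$ and $|y|^{-1/\beta}\approx s/\ft$, so the last part of Lemma \ref{profile} applies. If $|x|\ge1$, then $\ell\approx\ft\approx q\approx1$. There the functions $\log\bar\rho,\bar u,\log\bar\theta$ and their first time derivatives lie in $S(1)$; for the time derivatives, use the limiting system.

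In all three regions we obtain the conditions on the reference flow in \eqref{H1}, together with
\[
\bar\rho\approx\ft^{-\alpha},\qquad\bar c\approx\frac\ell\ft\,\ft^{\lambda/2}q^{k-1},\qquad\nu\approx\ft^{\delta_*+\lambda-1}q^{2k\omega-2},\qquad\bS(\nabla\bar u)\in S(q^{n_0}/\ft).
\]
For the last assertion in Case (A), note that $\bS(\nabla u^a)=2\mu s^{-1}DV\,(x\otimes x/|x|^2-I/3)$. It follows that $M\gtrsim\ft^{-\lambda/2}q^{1-k\omega}\gtrsim1$ and $M\bar c/\ell\gtrsim q^{k-k\omega}/\ft$. Since $n_0\ge k-k\omega$, this proves \eqref{H2}.

Next we verify \eqref{H3} for small $s$. For $|x|\ge1$ its left side is $\beta+O(s)$. For $|x|\le1$,
\[
\frac s\ell\,\bar u\cdot\nabla\ell=V\frac{|x|^2}{\ell^2}\ge-a-o(1)\qquad\text{as }s\to0 .
\]
The sound speed term is $O(s\ft^{\lambda/2-1})=o(1)$ in Case (A), and is at most $(\gamma\Theta_0)^{1/2}+o(1)$ in Case (B). Since $\beta-a=z>0$, and $z>(\gamma\Theta_0)^{1/2}$ in Case (B), we get \eqref{H3}.

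\medskip\noindent\textit{(ii) The error}: Define $\cR$, independently of $\eps$, by
\[
\cN[\bar\rho,\bar u,\bar\theta_0]=(\cR_1,\bar\theta_0^{1/2}\cR_2,\cR_3)\qquad(x\neq0).
\]
For $|y|\le1$, in terms of the error $r$ of Lemma \ref{jet},
\[
s\cR=\left(r_1,\ |y|^{n_0-k}(\tilde\Theta_*e^{Y_3})^{-1/2}r_2\,y,\ c_vr_3\right).
\]
Thus $\cR$ extends smoothly to $x=0$ and vanishes there to infinite order. For $s^\beta\le|x|\le1$ only the deleted terms remain. The dissipative ones lie in $S(\nu M^2)$, and the pressure term in Case (A) lies in $S(\bar c/\ell)$. For $|x|\ge1$ we have $\cR\in S(1)$. Altogether, uniformly for $\eps\le s^\beta$,
\[
\cR\in S(\ft^{\delta-1}q^K)\qquad\text{for every }K .
\]
This completes the verification of \eqref{H1}. Splitting the integral at $|x|=s^\beta$, we also get
\begin{equation}\label{source}
\int\ft|\cR|_m^2W\,dx\le C_{m,K}\int\ft^{\delta-1}q^2\ell^{-3}\,dx\le C_{m,K}\,s^{\delta-1}.
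\end{equation}

\medskip\noindent\textit{(iii) Uniform estimates}: For $0<\eps<T^\beta$, solve the nondegenerate problem
\begin{equation}\label{approx}
\cN[\rho,u,\theta]=\cN[\bar\rho,\bar u,\bar\theta]-(\cR_1,\bar c\,\cR_2,\cR_3),\qquad(\rho,u,\theta)=(\bar\rho,\bar u,\bar\theta)\text{ at }t=-T,
\end{equation}
for $t\le-\eps^{1/\beta}$. Then \eqref{defU} holds with the above $\cR$, and $U(-T)=0$.

Fix $K=K_0(8,1)$. As long as $|U|_6\le\eps_*$, Lemma \ref{key} and \eqref{source} give $E_{8,K}\le CT^\delta$. If $T$ is small, independently of $\eps$, then \eqref{sob} improves the assumption to $|U|_6\le\eps_*/2$. So the assumption holds throughout the interval of existence.

Now keep $T$ fixed. By induction on $m$, Lemma \ref{key}, \eqref{source} and \eqref{sob} bound $E_{m,K}$ for every $m$ and every large $K$. Thus the solution of \eqref{approx} exists on all of $[-T,-\eps^{1/\beta}]$, and
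\begin{equation}\label{flat}
|U|_m\le C_{m,K}\,q^K\ft^{\delta/2}\qquad\text{for all }m,K .
\end{equation}

\medskip\noindent\textit{(iv) Passing to the limit}: On compact subsets of $[-T,0)\times(\T^3\setminus\{0\})$, the bound \eqref{flat} and the equations control all space and time derivatives. The right side of \eqref{approx} tends to zero there as $\eps\to0$. A subsequence therefore converges to a solution of \eqref{NSF} for $x\ne0$, which satisfies \eqref{flat} with $\eps=0$.

All spatial derivatives of $U$ vanish to infinite order at $x=0$, locally uniformly in $t<0$. So do its time derivatives, by \eqref{Ueq}, since the coefficients and their derivatives grow at most like powers of $1/|x|$. Hence $\vr$, $\bar cw$ and $\vt$ extend smoothly across $x=0$, and so do $\rho$, $u$ and $\theta/\ell_0^{2k}$. As $k\omega$ is an integer, $\theta^\omega$ is smooth too. The equations hold at $x=0$ by continuity.

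The stated bounds and the convergence to the profile follow from step (i), \eqref{flat} and $Y=O(s^\delta)$. Away from $x=0$, all derivatives are bounded up to $t=0$, so the solution extends smoothly there. \qed

\begin{remark}
The data need not be radial. In step (iii), we may prescribe any $U(-T)\in C_c^\infty(\T^3\setminus\{0\})$ for which $E_{8,K}(-T)$ is sufficiently small, and the proof is unchanged.
\end{remark}

\section{Uniqueness and approximation by positive temperatures}

In this section we prove Theorem \ref{C}. Let $(\rho,u,\theta)$ be the solution of Theorem \ref{precise}. Constants may now depend on $T'$, so that $\ft\approx1$. We write $\bS=\bS(\nabla u)$. By Taylor's theorem, a smooth function that is $O(|x|^j)$ for an integer $j\geq0$ belongs to $S(\ell^j)$.

\medskip\noindent\textit{(i) Behavior of a second solution}: We claim that $\theta'\approx\ell_0^{2k}$ and $u'(t,0)=0$.

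Suppose first that $\omega\ge1$. Since $\theta'\ge0$ is smooth, $|\nabla\theta'|^2\le C\theta'$. The temperature equation then gives $|(\partial_t+u'\cdot\nabla)\theta'|\le C\theta'$, so $\theta'$ stays comparable to $\theta_0$ along particle paths. On the path starting at $0$, both $\theta'$ and $\nabla\theta'$ vanish, and so does the acceleration. As $u_0(0)=0$, this particle stays at rest. The flow is bi-Lipschitz, which proves the claim.

If $\omega<1$, then $\theta'\approx\ell_0^{2k}$ by assumption. At $x=0$ the momentum equation reduces to $\partial_tu'+u'\cdot\nabla u'=0$, so again $u'(t,0)=0$.

In both cases $\theta',\partial_t\theta'\in S(\ell_0^{2k})$. Every term of $\cN_3[\rho',u',\theta']$ other than viscous heating is therefore bounded, and hence the heating term is bounded too. This gives $|\bS(\nabla u')|\lesssim\ell_0^{k-k\omega}$.

\medskip\noindent\textit{(ii) Uniqueness}: Use \eqref{defU} with $\eps=0$, taking $(\rho,u,\theta)$ as the reference flow and $(\rho',u',\theta')$ as the solution. Then $\cR=0$, $\nu\approx\ell_0^{2k\omega-2}$ and $M\approx\ell_0^{1-k\omega}$.

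Although $w$ need not be bounded, step (i) shows that $\vr$, $\vt$, $X\vr$, $X\vt$, $D_t\vt$, $\bar cw/\ell_0$ and $\bS(G)/M$ are bounded. Inspect the formulas for $J_2$ and $J_3$ with these bounds. Apart from the two second-order terms, the right side of \eqref{Ueq} is $O(|U|+\nu M|XU'|)$. Hence \eqref{local} holds with $m=0$.

We integrate it against $\ell_0^{2k}\,dx$, as in step (iv) of Lemma \ref{key}. No boundary terms arise at the origin, because $|w|+|Xw|\lesssim\ell_0^{1-k}$. We obtain
\[
\frac d{dt}\int e_0\ell_0^{2k}\,dx\le C\int e_0\ell_0^{2k}\,dx ,
\]
and so $U=0$. This proves the first statement.

\medskip\noindent\textit{(iii) A reference flow with positive temperature}: Note that $kb$ is a positive integer. Write $\sigma=\eps^{2kb}$ and take
\[
(\bar\rho,\bar u,\bar\theta)=\left(\rho,\ u,\ (\theta^b+\sigma h(t))^{1/b}\right),
\]
where $h>0$ solves
\[
\frac{c_vh'}{bh}=\left(\frac{\kappa\Delta\theta+\bS:\nabla u}{\rho}-\dv u\right)(t,0),\qquad h(-T)=1 .
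\]
Then $\bar\theta\approx\ell^{2k}$ and $M\approx\ell^{1-k\omega}$. The conditions on the reference flow in \eqref{H1} and \eqref{H2} hold uniformly in $\eps$.

We compare it with the unforced classical solution having the same data. Put
\[
f=\frac{\sigma h}{\bar\theta^b}\in S(\eps^2/\ell^2),\qquad\mathcal H[\phi]=\frac{\kappa\dv(\phi^\omega\nabla\phi)+\phi^\omega\bS:\nabla u}{\phi}.
\]
Using $D_t\log\bar\theta=(1-f)D_t\log\theta+fh'/(bh)$, we find $\cR_1=0$ and
\[
\cR_2=\frac{\nabla(\rho(\bar\theta-\theta))-\dv((\bar\theta^\omega-\theta^\omega)\bS)}{\rho\bar c},\qquad
\cR_3=f\left(\frac{c_vh'}{bh}+\dv u\right)+\frac{(1-f)\mathcal H[\theta]-\mathcal H[\bar\theta]}{\rho}.
\]
We claim that $\cR\in S(\eps^2/\ell)$.

In Case (B), $\cR_2=\eps^2h(\nabla\rho-Lu)/(\rho\bar c)$ and
\[
(1-f)\mathcal H[\theta]-\mathcal H[\bar\theta]=-f(\kappa\Delta\theta+\bS:\nabla u).
\]
By the choice of $h$, the error $\cR_3$ is $f$ times a smooth function vanishing at $x=0$. The claim follows.

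In Case (A), $\Delta\theta$ and $\bS$ vanish at $x=0$, so the first term of $\cR_3$ is again $f$ times such a function. If $\omega<1$, the heating terms cancel exactly, since $(1-f)\theta^{\omega-1}=\bar\theta^{\omega-1}$. The remaining terms come in pairs, one with $\theta$ and one with $\bar\theta$. The pressure, viscous force and conduction terms belong respectively to
\[
S(\ell^{k-1}),\qquad S(\ell^{2k\omega+n-k-1}),\qquad S(\ell^{2k\omega-2}),
\]
and for $\omega\ge1$ the heating terms belong to $S(\ell^{2n})$. All these exponents are at least $1$, because $k\omega\ge2$ and $n\geq k-k\omega$. This proves the claim on $|x|\le\eps$, where $\ell\approx\eps$. On $|x|\ge\eps$ we have $1-f\approx1$ and $\bar\theta=\theta(1-f)^{-1/b}$. Each difference therefore gains a factor $\eps^2/\ell^2$, and the claim holds there as well.

\medskip\noindent\textit{(iv) Convergence}: For $K=0$, the claim gives
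\[
\int\ft|\cR|_m^2W\,dx\lesssim\eps^4\int\ell^{-5}\,dx\lesssim\eps^2 .
\]
Since $U(-T)=0$, the first statement of Lemma \ref{key} yields $E_{8,0}\lesssim\eps^2$ as long as $|U|_6\le\eps_*$. For small $\eps$, \eqref{sob} closes this bootstrap. Induction on $m$ then bounds every $E_{m,0}$. Hence the classical solution exists on $[-T,T']$ and $|U|\lesssim\eps$. As $\bar\theta\to\theta$ uniformly, the second statement follows. \qed

\end{document}
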